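\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\def\dist{\operatorname{dist}}
\def\diam{\operatorname{diam}}
\def\area{\operatorname{area}}
\def\vol{\operatorname{vol}}
\def\md{\operatorname{mod}}
\def\Crit{\operatorname{Crit}}
\def\sm{\setminus}
\def\C{{\mathbb C}}
\def\D{{\mathbb D}}
\def\CC{{\mathcal C}}
\def\II{{\mathcal I}}
\def\NN{{\mathcal N}}
\def\WW{{\mathcal W}}
\def\al{\alpha}
\def\be{\beta}
\def\ga{\gamma}
\def\de{\delta}
\def\vep{\varepsilon}
\def\om{\omega}
\def\La{\Lambda}

\theoremstyle{plain}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Typical conical rational maps]{Almost every conical rational map is hyperbolic or Collet--Eckmann}
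\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A rational map is conical if at every point of its Julia set one can pass to a fixed large scale with bounded degree infinitely often. We show that Lebesgue almost every conical map of any degree $d\geq2$ is either hyperbolic, or a slowly recurrent Collet--Eckmann map whose critical orbits are all dense in the sphere. No rate of expansion or recurrence is assumed.
\end{abstract}

\maketitle

\section*{Introduction}

Misiurewicz \cite{Mi} studied interval maps whose critical orbits stay away from the critical set, and Sands \cite{Sa} proved that they have measure zero in the real quadratic family. In the space of rational maps of degree $d$, Aspenberg showed that the Misiurewicz maps \cite{A1}, and more generally the semi-hyperbolic maps \cite{A3}, form a null set. On the other hand, Rees \cite{Re} found a set of positive measure of non-hyperbolic maps, and by \cite{A2} there is such a set of Collet--Eckmann maps.

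Behind these results lies the conjecture that almost every rational map is hyperbolic or non-uniformly expanding (see the introduction of \cite{ABC1}). For real quadratic maps this is a theorem of Lyubich \cite{L2} and Avila and Moreira \cite{AM1}. Almost every complex polynomial $z^d+c$ is hyperbolic or infinitely renormalizable, by Shishikura for $d=2$ (see \cite{AM2}) and by Avila, Lyubich and Shen \cite{ALS} in general.

For rational maps, the closest results start from a map which already expands at a definite rate. A slowly recurrent Collet--Eckmann map is a density point of Collet--Eckmann maps if its Julia set is the sphere \cite{A4}, and of hyperbolic maps otherwise \cite{ABC1}. With one critical point in the Julia set, slow recurrence is not needed \cite{ABC2}. These proofs use Levin's transversality theorem \cite{Le}, which requires the inverse derivatives along the critical orbits to be summable. The hypothesis in this paper is purely qualitative.

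Let $f$ be a rational map with Julia set $J(f)$ and critical set $\Crit(f)$. A \emph{pullback} of a connected set $Y$, of \emph{time} $n\geq0$, is a component of $f^{-n}(Y)$. Its \emph{degree} is the degree of $f^n$ on it.

\begin{Def}\label{conical}
A point $x\in J(f)$ is \emph{conical at scale $r>0$} if there are $D$ and infinitely many $n$ such that the pullback of $B(f^n(x),r)$ of time $n$ containing $x$ has degree at most $D$. The map $f$ is \emph{conical} if all points of $J(f)$ are conical at a common scale.
\end{Def}

Semi-hyperbolicity asks for bounded degree at all times $n$ \cite{CJY}. The topological Collet--Eckmann condition asks for it at a set of times of positive density, and holds for Collet--Eckmann maps \cite{PR}. In Definition \ref{conical} the times may be arbitrarily sparse, and nothing is required between them. For instance, the map may be as close to renormalizable as one likes at infinitely many scales.

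\begin{Main}\label{main}
Let $d\geq2$. Lebesgue almost every conical rational map $f$ of degree $d$ is either hyperbolic or has the following properties.
\begin{enumerate}
\item $J(f)=\hat\C$, and every critical orbit is dense in $\hat\C$.
\item There are $C,\ga>0$ such that for all $c\in\Crit(f)$ and $n\geq1$,
\[
|(f^n)'(f(c))|\geq C^{-1}e^{\ga n},\qquad \dist(f^n(c),\Crit(f))\geq e^{-C\log^2(n+1)}.
\]
\end{enumerate}
\end{Main}

Both alternatives have positive measure. In the second one, $f$ has an exponentially mixing absolutely continuous invariant probability measure \cite{PRL}. Theorem \ref{main} contains the main theorems of \cite{A1,A3}. It shows that the non-hyperbolic conical maps with non-empty Fatou set form a null set, and that almost every Collet--Eckmann map is slowly recurrent. It does not prove the full conjecture, since it says nothing about maps with non-conical points, such as infinitely renormalizable maps.

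\subsection{A second description of conical maps.}
Call $f$ \emph{generic} if it has no indifferent cycle, its critical points are simple, and their orbits are infinite and pairwise disjoint. The other maps lie in countably many proper real analytic sets, so almost every map is generic.

We say that \emph{pullbacks shrink} if, for some $\de_0>0$, the diameters of the pullbacks of the disks $B(z,\de_0)$, $z\in J(f)$, tend to zero uniformly as the time tends to infinity.

\begin{Prop}\label{equiv}
A generic map is conical if and only if its pullbacks shrink and each critical point in its Julia set is conical at some scale.
\end{Prop}

This is proved in Section \ref{shrinking}. For a critical point, failing to be conical is the metric counterpart of persistent recurrence. So among maps with shrinking pullbacks, persistent recurrence is the only remaining obstacle to the conjecture.

\begin{Cor}
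Almost every rational map with shrinking pullbacks is hyperbolic, or satisfies (1) and (2), or has a non-conical critical point in its Julia set.
\end{Cor}

\subsection{Good families.}
As in \cite{A1}, we first freeze the dynamics on the Fatou set. Let $f$ be generic and conical, with $N\geq1$ critical points in $J(f)$. We will see that the other $2d-2-N$ critical points are attracted to attracting cycles. Normalize $f$ and the nearby maps so that $0,1,\infty$ are fixed.

For each attracting cycle, record its multiplier and the ratios between the values of its linearizing coordinate at the critical points which it attracts. This defines a holomorphic map $b$ from a neighborhood of $f$ to $\C^{2d-2-N}$. Quasiconformal deformation of the quotient tori, marked by the critical orbits, gives a holomorphic local section of $b$. Hence $b$ is a submersion near $f$.

We call the fibers of $b$ \emph{good families}. They have dimension $N$. Two maps in a good family are conformally conjugate near these attracting cycles, by a conjugacy which matches the attracted critical orbits. The other $N$ critical points are called \emph{free}.

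\begin{Main}\label{slice}
In a good family of dimension $N\geq1$, almost every generic conical map whose free critical points all lie in the Julia set satisfies (1) and (2).
\end{Main}

\begin{proof}[Proof that Theorem \ref{slice} implies Theorem \ref{main}]
The set of conical maps is coanalytic, hence measurable, and all the properties involved are invariant under M\"obius conjugacy. A generic conical map with $N=0$ is hyperbolic. For each $N\geq1$, cover the normalized generic conical maps with $N$ critical points in the Julia set by countably many neighborhoods as above, and apply Fubini's Theorem.
\end{proof}

Several ideas in the proof come from earlier work. Nice sets for rational maps, and quasiconformal perturbations supported in them, were used by Rivera-Letelier \cite{RL}. The equation in Section \ref{transv} is modeled on Thurston's pullback map \cite{DH} and Epstein's deformation spaces \cite{Ep}. The nest in Section \ref{nest} is a variant of Lyubich's principal nest, and the exclusion of early central returns follows \cite{L1,AM1,ALS}. Deducing exponential growth from the statistics of close returns goes back to Benedicks and Carleson \cite{BC}.

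\section{Definitions and outline of the proof}

An open set $U$ with finitely many components, all simply connected, is \emph{nice} if $f^n(\partial U)\cap U=\emptyset$ for all $n\geq1$. If two pullbacks of components of $U$ meet, the one of larger time is contained in the other. The components of $\bigcup_{n\geq0}f^{-n}(U)$ are the \emph{entry domains} of $U$.

Let $Y$ be a simply connected domain and let $Y'\subset Y$ be connected. We write $\md(Y;Y')$ for the largest modulus of an annulus in $Y$ surrounding $Y'$. It is superadditive, and it drops by at most a factor $D$ under pullback by a proper map of degree $D$. For bounded $Y\subset\C$,
\begin{equation}\label{iso}
\area(Y')\leq e^{-4\pi\md(Y;Y')}\area(Y).
\end{equation}
The modulus is large if and only if the hyperbolic diameter of $Y'$ in $Y$ is small, and then this diameter is at most $Ce^{-2\pi\md(Y;Y')}$.

We use the following standard facts on sewing (see \cite{EM}). A $K$-quasiconformal self-map of $Y$ which is the identity on the ideal boundary moves points a bounded hyperbolic distance. Any collection of such maps on disjoint domains, extended by the identity, is a $K$-quasiconformal homeomorphism of $\hat\C$. Conversely, a quasiconformal homeomorphism of $\hat\C$ which preserves $Y$ and fixes $\partial Y$ pointwise is the identity on the ideal boundary.

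For a bounded Beltrami differential $\mu$ on $Y$, put
\[
|\mu|_Y=\sup\Bigl|\int_Y\mu q\Bigr|,
\]
where $q$ runs over the holomorphic quadratic differentials with $\int_Y|q|\leq1$. Define $|\mu|_Y^*$ in the same way, but allow $q$ one simple pole. For a nice set we take the maximum over its components. In a Riemann coordinate centered at the pole, $q=(a/\zeta+q_0)\,d\zeta^2$ with $q_0$ holomorphic and $|a|+\int|q_0|\leq C$. It follows that
\begin{equation}\label{smallmass}
\int_{Y'}|q|\leq C\vep\quad\text{if $Y'$ has hyperbolic diameter at most $\vep$ in $Y$.}
\end{equation}

A sequence of Beltrami differentials $\mu_n$ on domains $Y_n$, with $\|\mu_n\|_\infty\leq1$, is \emph{negligible} if $\phi_n^*\mu_n\to0$ weakly for every choice of Riemann maps $\phi_n:\D\to Y_n$.

\begin{Lem}\label{negl}
A negligible sequence remains negligible after pullback by proper maps of bounded degree between simply connected domains. It also remains negligible after modification on boundedly many sets whose hyperbolic diameters tend to zero. Moreover, it satisfies $|\mu_n|^*_{Y_n}\to0$.
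\end{Lem}

\begin{proof}
Blaschke products of bounded degree fixing $0$ have non-constant limits, which gives the first statement. The second is clear. For the third, write $q$ as above. The term $a/\zeta$ is handled by weak convergence. Split $q_0$ by a uniformly smooth partition of unity subordinate to hyperbolic unit balls of bounded overlap. After its ball is moved to the origin, each piece lies in a fixed compact subset of $L^1$, multiplied by the mass of $q_0$ on the doubled ball. Summing over the balls gives the result.
\end{proof}

The proof of Theorem \ref{slice} goes as follows. We choose small nice neighborhoods of the critical points, and deform $f$ by maps which are quasiconformal conjugacies outside them. If the Beltrami differentials involved are negligible near the critical values, the inverse function theorem gives a polydisk of definite size in which these values move independently. This replaces the usual transversality condition. Initially it holds because a conical map has no invariant line field, and then it propagates along a nest.

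We have no bound on the distortion of Lebesgue measure in these polydisks, and we do not need one. The density is the squared modulus of a holomorphic function, so it cannot concentrate on a small set in the interior. Since the polydisks have bounded overlap, events which are rare in the dynamical plane are rare for the critical values (Proposition \ref{transfer}). The rest of the proof consists of estimates in the dynamical plane.

\section{Shrinking}\label{shrinking}

\begin{Lem}\label{shrink}
The pullbacks of a conical map shrink.
\end{Lem}

\begin{proof}
Let $r$ be the scale. We claim that no non-degenerate continuum $\Gamma$ meeting $J(f)$ has $\diam f^n(\Gamma)\leq r/2$ for all $n\geq0$. Indeed, take $x\in\Gamma\cap J(f)$. At the times in Definition \ref{conical}, $\Gamma$ lies in a pullback of $\overline B(f^n(x),r/2)$, and the surrounding pullback of $B(f^n(x),r)$ has bounded degree. By the Shrinking Lemma of \cite{LM}, the diameters of such sets tend to zero.

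Let $\vep<r/2$ be so small that the components of the preimage of any set of diameter at most $\vep$ have diameter at most $r/2$. Suppose that arbitrarily small disks centered on $J(f)$ have pullbacks of diameter larger than $\vep$, and for each disk take such a pullback of least time. These times tend to infinity, and a Hausdorff limit contradicts the claim. So for some $\de_0$, all pullbacks of disks of radius $\de_0$ centered on $J(f)$ have diameter at most $\vep$. If they did not shrink, a Hausdorff limit would again contradict the claim.
\end{proof}

Until Subsection \ref{setE}, $f$ is a generic map with shrinking pullbacks, $\CC=\Crit(f)\cap J(f)$, $N=|\CC|$, and $v_c=f(c)$. By continuity, \emph{all} pullbacks of a sufficiently small disk centered on $J(f)$ are small. In particular we may take $\de_0$ so that they are simply connected.

There is no rotation domain, since backward orbits of small disks in it do not shrink. So the Fatou set consists of attracting basins. A compact forward invariant subset of $J(f)\sm\CC$ is hyperbolic, because small disks pull back conformally along its orbits and shrink. Being hyperbolic and nowhere dense, such a set has zero area.

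\subsection{Nice sets.}

\begin{Lem}\label{nice}
Let $S\subset J(f)$ be a finite set of non-periodic conical points. Then there are nice sets $V\supset S$ with arbitrarily small components, each of which meets $S$.
\end{Lem}

\begin{proof}
We may assume that the points of $S$ are conical at scale $\de_0$, with a common bound $D$. Let $x\in S$, let $P\ni x$ be a pullback of $B(f^n(x),\de_0)$ of degree at most $D$, and put $\sigma=\dist(x,\partial P)$. By compactness of normalized $D$-valent functions, there are $\kappa=\kappa(D)\geq10$ and $\theta>0$ with the following property. If $\kappa^{-|S|}\sigma/8\leq\rho\leq\sigma/8$, and $\Gamma\subset B(x,3\rho)$ is a continuum of diameter at least $\rho/8$, then
\begin{equation}\label{valent}
\diam f^j(B(x,3\rho))\leq\frac{\kappa}{10}\diam f^j(\Gamma)\quad(0\leq j\leq n),\qquad \diam f^n(\Gamma)\geq\theta .
\end{equation}

We choose disks $B_x=B(x,\rho_x)$ one at a time. Take a point $x\in S$ which has not been discarded, and a very large $n$ as above. By the pigeonhole principle we can choose $\rho_x$ in the above range so that every point of $S$ whose orbit meets $\kappa B_x$ also has its orbit meeting $B_x$. Discard all these points. We take $n$ so large that all pullbacks of $2B_x$ have diameter less than $\theta$, and less than $\rho_y/4$ for each earlier $y$.

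We claim that a pullback of $2B_y$ of time $j$ which meets $2B_x$ has diameter at most $\rho_x/4$, unless $y=x$ and $j=0$. This is clear if $y$ was chosen after $x$. Otherwise a counterexample contains a continuum $\Gamma$ as in (\ref{valent}), and the second inequality forces $j<n$.

If $y$ was chosen before $x$, the first inequality gives $f^j(x)\in\kappa B_y$, so $x$ would have been discarded. If $y=x$, then $j$ is large, since $x$ is not periodic and $\rho_x$ is small. Also $f^n(\Gamma)\subset f^{n-j}(P)$, which is a pullback of time $j$ of a disk of radius $\de_0$. Its diameter is less than $\theta$, a contradiction. This proves the claim.

By the claim and induction on $k$, every component of $\bigcup_{j\leq k}f^{-j}(\bigcup B_x)$ lies in a pullback of some $2B_y$. So the backward invariant open set $\bigcup_jf^{-j}(\bigcup B_x)$ contains $S$ and has small components. Fill their holes. The resulting open set $O$ is still backward invariant, and its components are small and simply connected. The complement of $O$ is forward invariant, so the components of $O$ which meet $S$ form a nice set.
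\end{proof}

Now let $V\supset\CC$ be a nice set. We assume that each component meets $J(f)$ and contains at most one critical point, and that $\overline V$ avoids $0,1,\infty$ and the closures of the attracted critical orbits. The pullbacks of the components of $V$ are called \emph{pieces}. They are simply connected, and $f$ has degree one or two on each piece of positive time.

\begin{Lem}\label{edge}
There are $\eta>0$ and a neighborhood $\NN$ of $\CC$ such that each disk $B$ of radius at most $\eta$ centered on $\partial V$ satisfies one of the following.
\begin{itemize}
\item $B$ lies in the Fatou set and its orbit avoids $\NN$.
\item Some $f^k$ is univalent on $2B$, the sets $B,\dots,f^k(B)$ avoid $\NN$, and $\diam f^k(B)\geq\eta$.
\end{itemize}
\end{Lem}

\begin{proof}
The set $K(V)$ of points which never enter $V$ contains $\partial V$, and $K(V)\cap J(f)$ is hyperbolic. Iterate $2B$ as long as it remains small and its center remains in a fixed small neighborhood of this hyperbolic set. The iterates are univalent and expanding. If the image reaches a definite size first, we have the second case. Otherwise $B$ lands in a fixed compact subset of the Fatou set, whose orbit stays away from $\CC$.
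\end{proof}

\subsection{Long conformal pullbacks.}

\begin{Lem}\label{stretch}
Let $c\in\CC$ be conical. There are a non-periodic point $x_c\in\om(c)$ and a disk $Q'\ni x_c$ such that every disk $Q\ni x_c$ has the following property.
\begin{itemize}
\item[$(*)$] For every $n$ there is $k\geq n$ such that $f^k(v_c)\in Q$ and the pullback of $Q'$ of time $n$ containing $f^{k-n}(v_c)$ has degree one.
\end{itemize}
\end{Lem}

\begin{proof}
Suppose that $\om(c)$ contains a periodic point. It is repelling, and the orbit of $c$ does not land on it. So $\om(c)$ contains a backward orbit of distinct points converging to its cycle. Any sufficiently late point of this backward orbit will do.

Otherwise, take pullbacks to $v_c$ of bounded degree whose times tend to infinity. Each of them meets critical points at a bounded number of steps. Along a subsequence, the distance of each such step from the end is constant or tends to infinity. Remove a fixed number of final steps, including all those at constant distance. What remains ends with an arbitrarily long conformal pullback of a disk of fixed radius. Let $x_c$ be a limit of the centers of these disks.
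\end{proof}

Let $\WW_n$ be the family of all pullbacks of those pieces which $f^n$ maps conformally onto a component of $V$. The union of $\WW_n$ is backward invariant, and its components are the maximal members of $\WW_n$. The images of a maximal member are distinct maximal members until time $n$ is reached. So \emph{a maximal member is mapped onto a component of $V$ with degree at most $2^N$}.

\begin{proof}[Proof of Proposition \ref{equiv}]
One direction is Lemma \ref{shrink}. For the other, use Lemma \ref{nice} to find $V\supset\CC$ whose pieces are much smaller than the distances $\dist(x_c,\partial Q')$ in Lemma \ref{stretch}. Let $x\in J(f)$. If $\om(x)\cap\CC=\emptyset$, then the pullbacks of disks of radius $\de_0$ along the orbit of $x$ have bounded degree.

If $c\in\om(x)\cap\CC$, then the orbit of $x$ follows each of the stretches in $(*)$, and afterwards enters $V$. So for each $n$, $x$ lies in a maximal member of $\WW_n$. This member is mapped onto a component of $V$ with degree at most $2^N$, sending $x$ to a point $y$. By Lemma \ref{edge} and Koebe's Theorem, $B(y,\dist(y,\partial V))$ has a univalent iterate which covers a disk of definite radius around the image of $y$. Hence $x$ is conical at a scale independent of $x$.
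\end{proof}

\subsection{A common puzzle.}\label{setE}
From now on we assume that Theorem \ref{slice} fails in some good family. We identify the free critical points of its maps with a fixed index set $\CC$.

\begin{Lem}\label{common}
There are a coordinate ball $\Sigma$ in this family, a compact set $E\subset\Sigma$ of positive measure consisting of counterexamples, and a holomorphic motion $\iota_g$ of $\hat\C$ over $\Sigma$, with the following properties.
\begin{itemize}
\item The sets $V(g)=\iota_g(V)$ are nice and contain the free critical points, at most one in each component. Their closures avoid $0,1,\infty$ and the closures of the other critical orbits.
\item The motion conjugates the dynamics on the orbit of $\partial V$, and near the attracting cycles it is the conformal conjugacy of the good family.
\item For $f\in E$, the diameters of the pieces tend to zero with their time, and for each $n$ every $v_c$ lies in a member of $\WW_n$.
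\end{itemize}
\end{Lem}

\begin{proof}
Take a set of counterexamples of positive measure with a common $\de_0$. For each choice of rational disks $Q_c\subset Q_c'$, $c\in\CC$, consider the subset on which $(*)$ holds for every $c$. Almost every counterexample $f_0$ is a density point of each of these countably many subsets which contains it.

Fix such an $f_0$, and apply Lemma \ref{nice} to $S=\CC\cup\{x_c\}$. Choose rational disks with $x_c\in Q_c\Subset V_c\Subset Q_c'$, where $V_c$ is the component of $V$ containing $x_c$. Once the motion is constructed, we take for $E$ a compact part of the corresponding subset, close to $f_0$. The last property then follows.

For $g$ close to $f_0$, the conformal conjugacy near the attracting cycles matches the critical orbits. So it extends by finitely many pullbacks to any given compact subset of the Fatou set. Choose this subset so large that the rest of $K(V)$ lies in a small neighborhood of the hyperbolic set $K(V)\cap J(f_0)$. There the inverse branches contract uniformly, and pulling back along them extends the conjugacy to a holomorphic motion of $K(V)$. After shrinking $\Sigma$, this motion extends to the sphere \cite{BR}. Since $\iota_g(K(V))$ is forward invariant, $\iota_g(V)$ is nice.
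\end{proof}

In the next two sections, constants $C$ depend only on $\Sigma$, $E$ and $d$.

\section{Transversality}\label{transv}

\subsection{The transversality condition.}
A \emph{system} for $f\in\Sigma$ is a nice union $X$ of pieces $X_c\ni c$, $c\in\CC$, of positive time, such that the pieces $W_c=f(X_c)$ are disjoint from each other and from $X$. Put $W=\bigcup W_c$, and fix Riemann maps $\phi_c:\D\to W_c$ with $\phi_c(0)=v_c$.

Each entry domain of $X$ is mapped conformally onto a component of $X$, and is either contained in $W$ or disjoint from it. If $W_c$ is itself an entry domain, mapped onto $X_{c'}$, we call $c$ a \emph{child} of $c'$. Otherwise $c$ is a \emph{root}. No piece is periodic, so following parents always leads to a root.

Let $\II(X)$ be the set of Beltrami differentials $\mu$ with $\|\mu\|_\infty\leq1$ which vanish outside the entry domains of $X$ and satisfy $f^*\mu=\mu$ outside $X$. Such a $\mu$ is determined by its restriction to $X$, which is arbitrary. If $X'\subset X$, then $\II(X')\subset\II(X)$.

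\begin{Def}
The system $X$ is \emph{transversal} if $|\mu|^*_{W_c}\leq\vep_0$ for every root $c$ and every $\mu\in\II(X)$. Here $\vep_0=\vep_0(d)\leq1/2$ is a small constant, fixed in the proof of Lemma \ref{chart}.
\end{Def}

A \emph{$K$-equivalence} from $(f,X)$ to $g\in\Sigma$ is a pair $(h,\chi)$ of homeomorphisms of $\hat\C$ with the following properties.
\begin{itemize}
\item The maps $h$ and $h\circ\chi$ are $K$-quasiconformal, $h$ fixes $0,1,\infty$, and $\chi$ is the identity outside $W$.
\item We have $g\circ h=h\circ f$ outside $X$, and $g\circ h=h\circ\chi\circ f$ on $X$.
\item The map $h$ is conformal almost everywhere outside the entry domains of $X$. It sends each component of $V(f)$ to the corresponding component of $V(g)$, and equals $\iota_g\circ\iota_f^{-1}$ on $\partial V(f)$.
\end{itemize}
The critical value of $g$ is $h(\chi(v_c))$, and its orbit is the $h$-image of the $f$-orbit of $\chi(v_c)$ up to the first entry to $X$. We call
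\[
\zeta_c=\phi_c^{-1}(\chi(v_c))\in\D
\]
the \emph{position} of this critical value.

By induction on the time, $h$ sends each piece which is not strictly inside an entry domain of $X$ to a piece of $g$. This correspondence preserves the dynamics and the degrees. In particular $h(X)$ is a system, and equivalences can be inverted and composed.

A \emph{rule} is an assignment $f\mapsto X(f)$ on a subset of $E$ with the following property. For every equivalence from $(f,X(f))$ to $g$, the system $h(X(f))$ depends only on $g$, and equals $X(g)$ if the latter is defined. All our systems will be defined by inspecting, in order of time, the pieces containing $W_c$ and their images. By the preceding paragraph, such a definition gives a rule.

For a fixed rule, let $d_T(f,g)$ be the infimum of $\log K$ over all $K$-equivalences. It is symmetric and satisfies the triangle inequality. We write $\Delta_\rho$ for the polydisk of radius $\rho$ in $\C^N$.

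\begin{Lem}\label{chart}
There are $\rho_0,\vep_1>0$ with the following property. Let $X=X(f)$ be a transversal system given by a rule, and suppose that each $W_c$ is a piece of degree at most $D$. Then there are a holomorphic map $\Phi:\Delta_{\rho_0}\to\Sigma$ with $\Phi(0)=f$, and $2$-equivalences from $f$ to $\Phi(t)$, with positions $\zeta_c(t)$, such that:
\begin{enumerate}
\item[(a)] $d_T(\Phi(t),\Phi(t'))\leq C|t-t'|$;
\item[(b)] if $d_T(f,g)<\vep\leq\vep_1$, then $g=\Phi(t)$ for some $|t|\leq C\vep$;
\item[(c)] $\Phi$ is at most $D^N$-to-one;
\item[(d)] for $t\in\Delta_{\vep_1}$ we have $|\zeta_c(t)|<1/2$, and for each Borel set $A\subset\D$,
\[
\vol\{t\in\Delta_{\vep_1}:\zeta_c(t)\in A\}\leq C\area(A)^{1/2}.
\]
\end{enumerate}
\end{Lem}

\begin{proof}
\emph{The equation.} For $\nu$ in the unit ball of $L^\infty(\D)$, let $w^\nu$ be the solution of the Beltrami equation which equals $z+O(1/z)$ outside $\D$. Let $\Theta(\nu)$ be the pair consisting of the Schwarzian derivative of $w^\nu$ outside $\D$, in the Bers norm, and the number $w^\nu(0)$. The map $\Theta$ is bounded and holomorphic, and $\|D\Theta(0)\nu\|\leq C|\nu|^*_\D$ (see \cite{Leh}). Its derivative has a bounded right inverse $s$. This is obtained from the Ahlfors--Weill section by adding a multiple of $\nu(\zeta)=\zeta$, which to first order moves $w^\nu(0)$ but not the Schwarzian. We apply $\Theta$ and $s$ coordinatewise to $N$-tuples.

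Given $\nu=(\nu_c)$, let $\mu_\nu\in\II(X)$ be equal to $(\phi_c^{-1}\circ f)^*\nu_c$ on $X_c$, and put $(\mathcal A\nu)_c=\phi_c^*\mu_\nu$. Consider the equation
\begin{equation}\label{eq}
\Theta(s\xi)-\Theta(\mathcal As\xi)=(0,t),\qquad t\in\C^N .
\end{equation}
The derivative of the left side at $\xi=0$ is $I-D\Theta(0)\mathcal As$. In the operator $D\Theta(0)\mathcal As$, the row of a root has norm at most $C\vep_0$. The row of a child is bounded and depends only on the coordinate of its parent. So this operator is a bounded nilpotent one plus an error of norm at most $C\vep_0$.

For $\vep_0$ small, the derivative therefore has a uniformly bounded inverse. By Cauchy's estimates and the inverse function theorem, (\ref{eq}) has a unique small solution $\xi(t)$, holomorphic on a polydisk of uniform radius. Put $\nu(t)=s\xi(t)$.

\emph{The map $\Phi$.} By (\ref{eq}), $w^{\nu_c}$ and $w^{(\mathcal A\nu)_c}$ agree outside $\D$. So $(w^{(\mathcal A\nu)_c})^{-1}\circ w^{\nu_c}$ is a self-map of $\D$ which is the identity on the boundary. Transport these maps to $W$ and extend by the identity to get $\chi_t$. The quasiregular map $F_t$, equal to $\chi_t\circ f$ on $X$ and to $f$ elsewhere, preserves $\mu_{\nu(t)}$.

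Let $h_t$ be the normalized solution of the Beltrami equation for $\mu_{\nu(t)}$, and put $\Phi(t)=h_t\circ F_t\circ h_t^{-1}$. This is a rational map. It depends holomorphically on $t$, because $h_t$ does and $\Phi(t)\circ h_t=h_t\circ f$ outside $X$.

The map $h_t$ is conformal near the attracting cycles and conjugates the attracted critical orbits. Hence $\Phi(t)\in\Sigma$ if $\rho_0$ is small. For $z\in\partial V(f)$ and small $t$, the points $h_t(z)$ and $\iota_{\Phi(t)}(\iota_f^{-1}(z))$ agree. This follows from expansivity if $z\in J(f)$, and from uniqueness of the conformal conjugacy otherwise. By analyticity they agree for all $t$. So $(h_t,\chi_t)$ is an equivalence. Since $\nu(t)$ is Lipschitz, (a) holds.

\emph{Proof of (b).} Let $(h,\chi)$ be an equivalence of small dilatation, and let $\nu_c$ be the Beltrami coefficient of $h\circ\chi\circ\phi_c$. Then $h$ has coefficient $\mu_\nu$. Choose a small $\xi$ with $\Theta(s\xi)=\Theta(\nu)$. Transported to $W$, the maps $(w^{\nu_c})^{-1}\circ w^{s\xi_c}$ give a self-map $k$ of $W$ which fixes the ideal boundary and the points $v_c$.

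Lift $k$ by $f$ to a self-map of $X$ fixing the ideal boundary. Pull it back to all entry domains and extend by the identity. Call the result $\tilde k$. Then $h\circ\tilde k$, together with the map $\tilde k^{-1}\circ\chi\circ k$ on $W$, is an equivalence from $f$ to the same $g$. Its coefficients are $\mu_{s\xi}$ and $s\xi$. Hence $\xi$ solves (\ref{eq}) for some $t$ with $|t|\leq C\|\nu\|_\infty$, and $g=\Phi(t)$.

\emph{Proof of (c).} Suppose $\Phi(t)=g$, and let $f^j$ map $W_c$ onto a component $V_0$ of $V(f)$. The pieces $h_t(W_c)$ and $h_t(V_0)$ depend only on $g$, and so does the action of $h_t$ on the ideal boundary of $V_0$. On $W_c$, the maps $F_t^j$ and $f^j$ are at bounded hyperbolic distance in $V_0$. So the action of $h_t$ on the ideal boundary of $W_c$ is a lift of its action on that of $V_0$. There are at most $D$ such lifts. The lift and the critical value of $g$ determine $\Theta(\nu_c(t))$, and these quantities determine $t$.

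\emph{Proof of (d).} Put $H_t(\zeta)=w^{(\mathcal A\nu(t))_c}(\zeta)-w^{(\mathcal A\nu(t))_c}(0)$. This is a holomorphic motion of $\C$ fixing $0$, and (\ref{eq}) says that $t_c=H_t(\zeta_c(t))$. Choose a uniform $r_0<1/2$ with $|H_t(\zeta)|\leq\rho_0/6$ for $|\zeta|\leq r_0$. Then $|\zeta_c(t)|\leq r_0$ for small $t$.

Fix the other coordinates $t'$ of $t$. For $|\lambda|<3$ and $|\zeta|\leq r_0$, Rouch\'e's Theorem gives a unique solution $\tau=\tau_\lambda(\zeta)$ of
\[
\tau=H_{\lambda(\tau,t')}(\zeta),\qquad|\tau|<\rho_0/3 .
\]
It is holomorphic in $\lambda$ and injective in $\zeta$, and $\tau_0$ is the identity. By S{\l}odkowski's Theorem \cite{Sl}, $\tau_1$ extends to a $2$-quasiconformal map of $\C$. Astala's area distortion theorem \cite{As} gives $\area(\tau_1(A))\leq C\area(A)^{1/2}$ for $A\subset B(0,r_0)$. Since $t_c=\tau_1(\zeta_c(t))$, integration over $t'$ gives (d).
\end{proof}

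\subsection{From the dynamical plane to the parameter space.}

\begin{Prop}\label{transfer}
Let a rule assign a transversal system to each $f\in E'\subset E$, with all $W_c$ of degree at most $D$. For each $f\in E'$ and $c\in\CC$, let $A_c(f)\subset\D$ be a Borel set of area at most $a$. Then every $g\in E'$, outside a set of measure at most $CD^Na^{1/2}$, is the target of a $2$-equivalence from some $f\in E'$ whose positions satisfy
\[
|\zeta_c|<1/2\quad\text{and}\quad\zeta_c\notin A_c(f)\qquad\text{for all }c\in\CC .
\]
\end{Prop}

\begin{proof}
Fix constants $\vep\ll\rho\ll\vep_1$. Let $\{f_i\}$ be a maximal $\vep$-separated subset of $E'$ for $d_T$, and let $\Phi_i$ be the maps of Lemma \ref{chart}. By (b), the sets $\Phi_i(\Delta_{\rho/2})$ cover $E'$.

The sets $\Phi_i(\Delta_\rho)$ have bounded overlap. Indeed, suppose that several of them, including the first, share a point. By (a) and (b), their centers have the form $f_i=\Phi_1(t_i)$. By (a), the points $t_i\in\Delta_{\rho_0}$ are uniformly separated, so their number is bounded.

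Let $J_i$ be the complex Jacobian of $\Phi_i$. By (c) and the bounded overlap,
\[
\sum_i\int_{\Delta_\rho}|J_i|^2\leq CD^N\vol(\Sigma).
\]
All terms are positive by (c), so there are countably many. Since $|J_i|^2$ is plurisubharmonic, its supremum on $\Delta_{\rho/2}$ is at most $C\int_{\Delta_\rho}|J_i|^2$. By (d), the set of $t\in\Delta_{\rho/2}$ with $\zeta_c(t)\in A_c(f_i)$ for some $c$ has volume at most $Ca^{1/2}$. So its image has measure at most $Ca^{1/2}\int_{\Delta_\rho}|J_i|^2$. Now sum over $i$.
\end{proof}

\section{The nest}\label{nest}

\subsection{The first transversal systems.}
For $f\in E$ and large $n$, let $X(n)$ be the union of the maximal members of $\WW_n$ which contain the points of $\CC$. This is a system, and $W_c$ is the maximal member containing $v_c$. The diameters of these pieces tend to zero as $n\to\infty$.

Follow $W_c$ until it is mapped onto a component of $V$. If an earlier image contains a critical point, then that image is a component of $X(n)$, and $c$ is a child. Otherwise $W_c$ is mapped conformally, and the earlier images are disjoint from $X(n)$ by maximality.

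We say that a sequence of systems for $f$ is \emph{fine} if the following holds for its roots $c$. Every sequence of elements of the sets $\II(X)$ is negligible on $W_c$, and the entry domains of $X$ in $W_c$ have hyperbolic diameters tending uniformly to zero. By Lemma \ref{negl}, the systems in a fine sequence are eventually transversal.

\begin{Lem}\label{first}
For every $f\in E$, the sequence $X(n)$ is fine.
\end{Lem}

\begin{proof}
It is enough to prove both properties on the components of $V$. Let $\mu_n\in\II(X(n))$. A weak limit of $\mu_n$ is $f$-invariant and vanishes on the Fatou set. A rational map which is not a Latt\`es map has no invariant line field on its set of conical points \cite[Theorem 1.1]{MR}. A generic map is not a Latt\`es map, so $\mu_n\to0$ weakly on $\hat\C$. Also, the diameters of all entry domains of $X(n)$ tend to zero.

Let $z_n\in V$ and $\rho_n=\dist(z_n,\partial V)$. By Koebe's Theorem, it suffices to show that these two facts persist on bounded sets after rescaling by $1/\rho_n$ at $z_n$. This is clear if $\rho_n$ stays away from $0$. If $\rho_n\to0$, fix $R$ and apply Lemma \ref{edge} to the disk of radius $R\rho_n$ centered at a nearest point of $\partial V$. In the first case of that lemma, the disk meets no entry domain. In the second, it is mapped to a definite size with bounded distortion, by an iterate which respects $\mu_n$ and the entry domains.
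\end{proof}

\begin{Lem}\label{recur}
For almost every $g\in E$, the orbit of each $v_c$ accumulates on $\CC$.
\end{Lem}

\begin{proof}
If it does not, then for all large $n$ it avoids $X(n)$, and $X(n)$ is transversal. Fix $n$. Apply Proposition \ref{transfer}, where $\phi_c(A_c(f))$ is the set of points of $W_c\cap J(f)$ which never enter $X(n)$. Here $a=0$. If $\zeta_c\notin A_c(f)$, then the critical value of $g$ either enters $X(n)$ or is attracted to an attracting cycle. The latter is impossible for $g\in E$.
\end{proof}

We remove this null set from $E$. Every free critical orbit then enters every system infinitely often.

Our next aim is to get rid of the children. Given a system $X$, let $G_c$ be the iterate which maps $X_c$, through the components of its ancestors, onto $W_{c'}$, where $c'$ is the root of $c$. It has degree at most $2^N$. The \emph{cells} in $X_c$ are the components of the $G_c$-preimages of the entry domains of $X$ in $W_{c'}$. Let $X'$ be the union of the cells containing the critical points.

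A cell in the component of a child is mapped onto a cell in the component of its parent. A cell in the component of a root is mapped onto a component of $X$. In both cases the intermediate images lie outside $X$. It follows that $X'$ is a system. Moreover, $f(X_c')$ is mapped conformally, without meeting $X'$ on the way, either onto the critical cell of an ancestor of $c$, or onto a whole component of $X$.

\begin{Lem}\label{refine}
For a fine sequence of systems $X$, the hyperbolic diameters of the cells in $X$ tend to zero, and every sequence of elements of the sets $\II(X')$ is negligible on the components of $X$. Consequently the sequence $X'$ is fine.
\end{Lem}

\begin{proof}
The first statement holds because $G_c$ has bounded degree. If $\mu\in\II(X')$, then $\mu=G_c^*\mu$ on $X_c$, except on the boundedly many cells which are critical or are mapped onto a critical cell of an ancestor. So the second statement follows from Lemma \ref{negl}. Finally, every entry domain of $X'$ in $X$ lies in a cell. The description of $f(X_c')$ above now shows that $X'$ is fine.
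\end{proof}

For a system $U$, the \emph{return domains} are the components of the set of points of $U$ which return to $U$. The \emph{core} of $U$ is the union of the return domains which contain critical points. If $U$ has no children, its cells are its return domains and $U'$ is its core.

\begin{Lem}\label{start}
For every $M$ there is a rule which assigns a system $U$ to each map in a subset of $E$ of measure at least $\vol(E)/2$, with the following properties.
\begin{itemize}
\item The components of $U$ are pieces of degree at most $C$.
\item Each return domain has modulus at least $M$ in its component of $U$.
\item If $X$ is the core of $U$, then $|\mu|^*_U\leq\vep_0$ for all $\mu\in\II(X)$.
\end{itemize}
\end{Lem}

\begin{proof}
Put $X_0=X(n)$ and $X_{i+1}=X_i'$ for $0\leq i\leq N$. Their components have bounded degree. Fix a small $\vep$. By Lemmas \ref{first} and \ref{refine}, if $n$ is large then the following holds on a subset of $E$ of almost full measure. For $i\leq N$, the system $X_i$ is transversal, its cells have hyperbolic diameter at most $\vep$, and $|\mu|^*_{X_i}\leq\vep_0$ for $\mu\in\II(X_{i+1})$.

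Consider the event that, for some child $c$ in $X_i$, the orbit of $v_c$ enters $X_i$ in the critical cell of the parent $c'$. Under a $2$-equivalence, this forces $\zeta_c$ to lie within hyperbolic distance $C\vep^{1/2}$ of the point which is mapped to $c'$. By Proposition \ref{transfer}, the event has measure at most $C\vep^{1/2}$.

Outside these events, the parent of a child in $X_{i+1}$ is a more remote ancestor in $X_i$. So the longest chain of ancestors becomes shorter at each step, and $X_N$ has no children. Take $U=X_N$.
\end{proof}

\subsection{Propagation of transversality.}
Let $U^0=U$ be given by Lemma \ref{start}, and let $U^1$ be its core. For $m\geq1$, let $U^{m+1}_c$ be the pullback of $U^{m-1}$ along the orbit of $c$ up to its first return to $U^m$. Let $X^m$ be the core of $U^m$. Then $W^m_c=f(X_c^m)$ is the entry domain of $U^m$ containing $v_c$.

A pullback of $U^{m-1}$ of positive time which contains a critical point lies in $X^{m-1}$. So by induction
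\[
X^m\subset U^{m+1}\subset X^{m-1}\subset U^m .
\]
For the same reason, the map from $U_c^{m+1}$ onto a component of $U^{m-1}$ has degree two, and its intermediate images are disjoint from $U^m$. Hence $U^{m+1}$ is a system, and $W_c^m$ has degree at most $C2^m$. The same observation gives the following extension property.
\begin{itemize}
\item[(E)] If $Y$ is a system with $X^m\subset Y\subset U^m$, then each entry domain $T$ of $Y$ lies in a domain $\hat T$ which the first entry iterate maps conformally onto a component of $U^m$.
\end{itemize}

Put $\La=2^{2N+10}$ and $k_0=4\La^2$. We impose the condition
\begin{itemize}
\item[$(G_m)$] For each $c\in\CC$, the first $k_0$ visits of $v_c$ to $U^m$ are outside $U^{m+1}$.
\end{itemize}
Let $\al_m=\min_c\md(U_c^m;U_c^{m+1})$. Let $\be_m$ be the infimum of the moduli of the return domains of $U^m$ in their components. Thus $\al_0\geq\be_0\geq M$.

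\begin{Lem}\label{induct}
If $M$ is large and $(G_j)$ holds for all $j<m$, then $\al_m\geq M\La^m$ and $X^m$ is transversal.
\end{Lem}

\begin{proof}
A component of $U^{j+1}$ is mapped with degree two onto a component $Y$ of $U^{j-1}$ (of $U^0$, if $j=0$). A return domain is sent to an entry domain $T\subset Y$ of $U^{j+1}$. The domain $\hat T$ in (E) lies in $Y$ by niceness. Hence $\be_{j+1}\geq\al_j/2$.

Assume $(G_j)$. Consider the pullbacks of $U^j$ to $v_c$ at its successive visits, up to its first entry to $U^{j+1}$. They are conformal, and each has modulus at least $\be_j$ in the preceding one. The first is $W_c^j$ and the last is $f(U_c^{j+2})$. Therefore
\begin{equation}\label{growth}
\al_{j+1}\geq\min_c\md(X^j_c;U_c^{j+2})\geq k_0\be_j/2 .
\end{equation}
So $\al_1\geq\La M$ and $\al_{j+1}\geq\La^2\al_{j-1}$, which gives the bound on $\al_m$.

Let $b_j$ be the supremum of $|\mu|^*_{U^j}$ over $\mu\in\II(X^j)$. Since $W^j_c$ is an entry domain of $U^j$, the system $X^j$ is transversal if $b_j\leq\vep_0$. This holds for $j=0$. Assume it for some $j<m$. Let $\mu\in\II(X^{j+1})$, and put $x=|\mu|_{X^j}$. In the next three estimates, $\vep$ denotes a quantity which is small when $M$ is large, uniformly in $j$.

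First, push a holomorphic quadratic differential on $X^j_c$ forward by the double cover onto a component of $U^j$. It acquires at most one simple pole. The double cover respects $\mu$ outside $X^{j+1}$, which is hyperbolically small in $X^j$ by (\ref{growth}). So (\ref{smallmass}) gives
\[
x\leq|\mu|^*_{U^j}+\vep .
\]

Second, by the Hahn--Banach Theorem there is $\mu'\in x\,\II(X^j)$ with $|\mu-\mu'|_{X^j}=0$. Let $q$ be a quadratic differential on a component of $U^j$ with at most one pole. Then $(\mu-\mu')q$ has integral zero on each entry domain of $X^j$, except possibly the one containing the pole. That one lies in a return domain of $U^j$, so it is hyperbolically small. Hence
\[
|\mu|^*_{U^j}\leq b_jx+\vep .
\]

Third, on $U^{j+1}$ the differential $\mu$ vanishes outside the return domains. On each non-critical return domain it is a conformal copy of $\mu$ on a component of $U^{j+1}$, which in turn is made of conformal copies of $\mu$ on $X^j$. Estimating the critical return domain and the one containing the pole by (\ref{smallmass}), we get
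\[
|\mu|^*_{U^{j+1}}\leq x+\vep .
\]

Since $b_j\leq1/2$, the first two estimates give $x\leq4\vep$. The third then gives $b_{j+1}\leq5\vep\leq\vep_0$.
\end{proof}

\begin{Prop}\label{positive}
If $M$ is large, the set $E_\infty$ of maps in Lemma \ref{start} which satisfy $(G_m)$ for all $m$ has positive measure.
\end{Prop}

\begin{proof}
Suppose that $f$ satisfies $(G_j)$ for $j<m$. Let $A_c(f)\subset\D$ correspond to the points of $W_c^m$ which enter $U^{m+1}$ during their first $k_0$ visits to $U^m$. For each $k\leq k_0$, consider the pullbacks of $U^m$ at the $k$th visit, along orbits which have not visited $U^{m+1}$ earlier. They are conformal and pairwise disjoint. By (\ref{iso}),
\[
\area A_c(f)\leq\pi k_0e^{-4\pi M\La^m}.
\]
Apply Proposition \ref{transfer} to the rule $X^m$. It shows that $(G_m)$ is the first condition to fail only on a set of measure at most $C2^{mN}e^{-2\pi M\La^m}$. For large $M$, the sum over $m$ is less than $\vol(E)/4$.
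\end{proof}

\section{Typical critical orbits}

From now on constants may depend on the map. We use Proposition \ref{transfer} in the following form.

\begin{Lem}\label{BC}
For $f\in E_\infty$, let $A_c^m(f)\subset\D$ be Borel sets of area at most $C(f)\La^{-m}$. Then for almost every $g\in E_\infty$ and all large $m$, there are $f\in E_\infty$ and a $2$-equivalence from $(f,X^m)$ to $g$ such that $|\zeta_c|<1/2$ and $\zeta_c\notin A_c^m(f)$ for all $c$.
\end{Lem}

\begin{proof}
Restrict to a subset on which $C(f)$ is bounded. Since $\sum2^{mN}\La^{-m/2}$ converges, Proposition \ref{transfer} and the Borel--Cantelli Lemma apply.
\end{proof}

\subsection{Density.}

\begin{Prop}\label{dense}
For almost every $g\in E_\infty$, the orbit of each $v_c$ is dense in $\hat\C$. In particular $N=2d-2$, and all maps in $E$ have Julia set $\hat\C$.
\end{Prop}

\begin{proof}
Let $f\in E_\infty$ and let $Q$ be a disk. We identify $W_c^m$ with $\D$. Let $A$ be the set of points of $W_c^m$ which enter $U^{m+1}$ and avoid $2Q$ up to and including that time. We show that $\area(A)\leq C\La^{-m}$.

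The set $A$ is covered by the entry domains $T$ of $U^{m+1}$ which meet it. Let $\hat T\subset W_c^m$ be the extension of $T$ to $U^m$ given by (E). For large $m$ all pullbacks of $U^m$ are small, so the images of $\hat T$ avoid $Q$ up to the time it reaches $U^m$. Continue with the double covers $U^m\to U^{m-2}\to\cdots$, down to a component $Y$ of $U^j$, where $j\in\{0,1\}$. In $Y$, fix a disk $B$ which some iterate $f^l$ maps into $Q$. Let $B_T\subset\hat T$ be its preimage.

Let $\psi:\D\to\hat T$ be a Riemann map sending $0$ to the point of $T$ which enters $U^{m+1}$ at a critical point. In Riemann coordinates, the map $\hat T\to Y$ is a Blaschke product of degree at most $2^m$. It sends $0$ into $U^{j+1}$, a fixed compact part of $Y$.

By Jensen's formula, the center of $B$ has a preimage $a$ with $1-|a|\geq C^{-1}2^{-m}$. By the Schwarz Lemma, a hyperbolic disk of definite radius around $a$ is mapped into $B$. Koebe's Theorem now gives
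\[
\area(B_T)\geq C^{-1}16^{-m}|\psi'(0)|^2,\qquad\area(T)\leq Ce^{-4\pi\al_m}|\psi'(0)|^2 .
\]

A point of $B_T$ first meets $Q$ after the entry time of $T$, and visits $U^m$ at most $m+l+1$ times in between. So it belongs to at most $Cm$ of the sets $B_T$. Summing over $T$, we get
\[
\area(A)\leq Cm16^me^{-4\pi M\La^m}\leq C\La^{-m}.
\]

Now fix $r>0$. Normalized $2$-quasiconformal maps are equicontinuous. So there is a finite collection of disks $Q$ such that the preimage of any disk of radius $r$ under any such map contains one of the disks $2Q$. Apply Lemma \ref{BC} to the union of the corresponding sets $A$. Since $v_c$ does enter $U^{m+1}$, for almost every $g$ its orbit meets every disk of radius $r$.
\end{proof}

\subsection{Close approaches.}
We use Euclidean disks around the critical values. Let $Z_1\subset Z_2\subset\cdots$ be subsets of $\C$, and let $s,\ell\geq1$ be integers. We say that $(s,\ell)$ is a \emph{gap} at $x$ if, for some $n$,
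\[
\emptyset\neq Z_n\cap B(x,2^{-s})\subset\overline B(x,2^{-s-\ell}).
\]

\begin{Lem}\label{gaps}
There are absolute constants $C$ and $\ell_0$ with the following property. For any sets $Z_n$ and any $R\geq1$, all $x\in\D$ outside a set of area $C/R$ satisfy
\[
\#\{s\leq S:(s,\ell)\text{ is a gap at }x\}\leq2^{-\ell/2}(S+R)\qquad\text{for all }S\geq1,\ \ell\geq\ell_0 .
\]
\end{Lem}

\begin{proof}
Suppose that $(s,\ell)$ is a gap at $x$ and at $x'$, with indices $n\leq n'$, and that $|x-x'|<2^{-s-1}$. A point of $Z_n$ close to $x$ belongs to $Z_{n'}\cap B(x',2^{-s})$. Hence $|x-x'|\leq2^{1-s-\ell}$.

Fix $\ell$. Let $A_s$ be the union of the dyadic squares of side $2^{-s-\ell}$ which contain a point with the gap $(s,\ell)$. Then $A_s$ has density at most $p=C4^{-\ell}$ in each dyadic square of side $2^{-s}$. Subtract from $1_{A_s}$ its averages over the squares of side $2^{-s}$. On $[-1,1]^2$, the resulting functions have squared norm at most $4p$, and they are orthogonal for $s$ in a fixed class modulo $\ell$. Thus
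\[
\sum_{s\leq S}1_{A_s}\leq pS+Y_S,\qquad\int Y_S^2\leq4\ell pS .
\]
For $\ell\geq\ell_0$, Chebyshev's inequality shows that the sum exceeds $2^{-\ell/2}(S+R)/2$ only on a set of area at most $C\ell2^{-\ell}S/(S+R)^2$. Sum this over $\ell$ and over $S=1,2,4,\dots$. For general $S$, use the next power of two.
\end{proof}

For a critical value $v$ of $g$, take $Z_n=\Crit(g^n)$. Let $\ell_s$ be the largest $\ell$ such that $(s,\ell)$ is a gap at $v$, or $0$ if there is none. It is finite, because the orbit of $v$ contains no critical point.

\begin{Prop}\label{dio}
For almost every $g\in E_\infty$ and each critical value $v$, there are $C,\ga>0$ such that
\begin{equation}\label{Dio}
\#\{s\leq S:\ell_s\geq\ell\}\leq CSe^{-\ga\ell}\qquad\text{for all }S,\ell\geq1 .
\end{equation}
\end{Prop}

\begin{proof}
Let $v=v_c$, and define $s_m$ by $\dist(v,\partial W_c^m)=2^{-s_m}$. By (E), $\md(W_c^m;W_c^{m+1})\geq\al_m$. So the \emph{window} $[s_m,s_{m+1}]$ has length at least $\La^m$ for large $m$.

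Let $Z_n^m$ be the set of points of $W_c^m$ whose first entry to $X^m$ takes place at a critical point, at a time less than $n$. These sets are respected by equivalences for the rule $X^m$. We claim that if $(s,\ell)$ is a gap at $v$, and $[s,s+\ell]$ lies in the $m$th window with $m$ large, then $(s,\ell-1)$ is a gap for the sets $Z^m_n$.

Put $r=2^{-s-\ell}$. Since $Z_n^m\subset\Crit(g^n)$, we only need a point of $Z_n^m$ within distance $2r$ of $v$. Take $z\in\Crit(g^n)$ with $|z-v|\leq r$. It lies in an entry domain $T$ of $X^m$, and $T$ contains a point of $Z_n^m$. By (E), applied at level $m+1$, $T$ extends to a conformal pullback $\hat T$ of $U^{m+1}$, with $\md(\hat T;T)\geq\al_{m-1}/2$. If $v\in\hat T$, then $\hat T\subset W_c^{m+1}$. So in any case
\[
\dist(z,\partial\hat T)\leq r+2^{-s_{m+1}}\leq2r .
\]
Hence $\diam T\leq r$, and the claim follows.

For $f\in E_\infty$, let $A_c^m(f)$ be the exceptional set of Lemma \ref{gaps} for the sets $\phi_c^{-1}(Z_n^m)$ and $R=\La^m$. Apply Lemma \ref{BC}. The map $h\circ\phi_c:\D\to W_c^m(g)$ is $2$-quasiconformal and sends $\zeta_c$ to $v$. It is uniformly quasisymmetric on $B(0,3/4)$. So a gap $(s,\ell)$ in the $m$th window, with $\ell$ large, gives a gap $(s',\ell')$ at $\zeta_c$ with $\ell'\geq\ell/C$ and $s'\leq C(s-s_m+1)$. Each $s'$ arises from at most $C$ values of $s$.

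Therefore, for large $m$ and $S\geq s_m$, the number of gaps $(s,\ell)$ in the $m$th window with $s\leq S$ is at most
\begin{equation}\label{window}
Ce^{-\ga\ell}\bigl(\min(S,s_{m+1})-s_m+\La^m\bigr).
\end{equation}
In particular, for large $m$ no gap covers a whole window. So if $s$ and $\ell$ are large and $(s,\ell)$ is a gap, there is a gap $(s'',\lfloor\ell/3\rfloor)$ in a single window, with $s\leq s''\leq s+\ell$. Sum (\ref{window}) over the windows with $s_m\leq S+\ell$. The terms $\La^m$ add up to at most $C(S+\ell)$. This gives (\ref{Dio}) with a smaller $\ga$, the finitely many small $s$ being absorbed in $C$.
\end{proof}

\section{Conclusion and proof of Theorem \ref{slice}}

Let $f\in E_\infty$ satisfy the conclusions of Propositions \ref{dense} and \ref{dio}. Such a map exists by Proposition \ref{positive}, and it has property (1) of Theorem \ref{main}. We show that it has property (2). This contradicts the definition of $E$.

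Choose $\de\leq\de_0$ so small that pullbacks of disks of radius $\de$ are simply connected, and lie in $U^0$ whenever they contain a critical point. Choose $t_0$ so that those of time at least $t_0$ have diameter less than $\de/2$.

For a point $x$, let $P_n\ni x$ be the pullback of $B(f^n(x),\de)$ of time $n$, and let $D_n$ be its degree. Call $k<n$ a \emph{hit} of $P_n$ if $f^k(P_n)$ contains a critical point.

\begin{Lem}\label{crude}
If $k$ is the first hit of $P_n$, then $D_n\leq C(n-k)^{1/10}$. Moreover, uniformly in $x$,
\begin{equation}\label{size}
\diam P_n\leq C\exp\Bigl(-C^{-1}\sum_{i\,t_0\leq n-2t_0}D_{it_0}^{-1}\Bigr)\leq Ce^{-\sqrt n/C}.
\end{equation}
\end{Lem}

\begin{proof}
Let $\tau_m$ be the least return time of a critical point to $U^m$. For $m\geq2$, no point of $U^m$ returns to $U^m$ in fewer than $\tau_{m-1}$ steps. So $(G_m)$ gives $\tau_{m+1}\geq k_0\tau_{m-1}$, and $\tau_m\geq C^{-1}\La^m$.

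Suppose that $P_n$ has $j$ hits, so that $D_n=2^j$. At the last hit, the image of $P_n$ lies in $U^0$. If it lies in $U^m$ at some hit, then it lies in $X^m\subset U^{m+1}$ at the preceding hit. So if $j\geq2$, some critical point returns to $U^{j-2}$ within $n-k$ steps. Since $\La\geq2^{10}$, this gives the bound on $D_n$.

If $n\geq k+t_0$, then $f^k(P_n)\subset B(f^k(x),\de/2)$, so $\md(P_k;P_n)\geq C^{-1}/D_k$. Adding these moduli gives (\ref{size}).
\end{proof}

Now let $x=v$ be a critical value. Put
\[
\rho_n=\dist(v,\partial P_n),\qquad r_n=\dist(v,\Crit(f^n)),\qquad H_n=\log_2^+(\rho_n/r_n),
\]
and $L_k=\max(1,-\log\dist(f^k(v),\Crit(f)))$. Let $L_n^*$ be the maximum of $L_k$ over the hits $k$ of $P_n$, or $1$ if there are none. Apply (\ref{size}) to the pullbacks $f^k(P_n)$. We find that
\begin{equation}\label{hits}
n-k\leq CL_k^2\quad\text{for each hit $k$ of $P_n$},\qquad D_n\leq C(L_n^*)^{1/5}.
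\end{equation}

\emph{Step 1: the derivative.} In Riemann coordinates centered at $v$ and $f^n(v)$, the map $f^n$ on $P_n$ is a Blaschke product $G$ with $G(0)=0$. By Koebe's Theorem, its $D_n-1$ critical points $a_i$ satisfy $|a_i|\geq2^{-H_n-4}$.

Divide $G'$ by the Blaschke product with zeros $a_i$. The quotient has no zeros in $\D$, and has modulus at least $1$ on the unit circle. Hence $|G'(0)|\geq\prod|a_i|$. On the other hand, the Schwarz Lemma gives $|G'(0)|\leq Ce^{-L_{n-1}}$. Therefore
\begin{equation}\label{deriv}
|(f^n)'(v)|\geq C^{-1}\rho_n^{-1}2^{-D_n(H_n+4)},\qquad L_{n-1}\leq CD_n(H_n+1).
\end{equation}

\emph{Step 2: a large $H_n$ produces a gap.} Suppose that $H_n\geq D_n\ell+1$. The disk $B(v,\rho_n)$ contains fewer than $D_n$ critical points of $f^n$. So one of $D_n$ consecutive annuli of ratio $2^\ell$ contains none of them. This gives a gap $(s,\ell)$ with $s\leq\log_2(1/\rho_n)+D_n\ell+1$, such that $B(v,2^{-s})$ lies in $P_n$ and contains a critical point of $f^n$.

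We have $\log(1/\rho_n)\leq Cn$ and $D_n\leq Cn^{1/10}$, while (\ref{Dio}) gives $\ell_s\leq C\log(s+1)$. It follows that $s\leq Cn$ and $\ell\leq C\log(n+1)$. In particular, for all $n$,
\begin{equation}\label{Hn}
H_n\leq CD_n\log(n+1).
\end{equation}

\emph{Step 3: deep returns are close to large gaps.} Let $\tau(s)$ be the least $j$ such that $f^j(B(v,2^{-s}))$ contains a critical point. We claim that if $L_k$ is large, there is $s\leq C(k+1)$ with
\begin{equation}\label{charge}
\ell_s^2\geq L_k,\qquad|k-\tau(s)|\leq C\ell_s^4 .
\end{equation}

If $P_{k+1}$ has a hit $k'$ with $L_{k'}>2L_k$, replace $k$ by $k'$, and repeat. The times decrease, so the process stops at some $j\leq k$. Put $L=L_j$. Then $L\geq L_k$ and $L^*_{j+1}\leq2L$. Summing a geometric series in (\ref{hits}) gives $k-j\leq CL^2$.

By (\ref{hits}) and (\ref{deriv}), we have $D_{j+1}\leq CL^{1/5}$ and $H_{j+1}\geq C^{-1}L^{4/5}$. So Step 2 applies with $n=j+1$ and $\ell=\lceil\sqrt L\,\rceil$. For the resulting $s$, the time $\tau(s)$ is a hit of $P_{j+1}$. Hence $0\leq j-\tau(s)\leq CL^2$, which proves (\ref{charge}).

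In particular $L_k\leq C\log^2(k+2)$. This is the recurrence estimate in (2). Together with (\ref{hits}) and (\ref{Hn}), it gives
\begin{equation}\label{loss}
D_n(H_n+4)\leq C\log^2(n+2).
\end{equation}

\emph{Step 4: exponential growth.} Let $A$ be large. By (\ref{hits}) and (\ref{charge}), each $n\leq T$ with $L_n^*\geq A^2$ lies within $C\ell_s^4$ of $\tau(s)$, for some $s\leq CT$ with $\ell_s\geq A$. By (\ref{Dio}), the number of such $n$ is at most
\[
C\sum_{s\leq CT,\ \ell_s\geq A}\ell_s^4\leq CT\sum_{\ell\geq A}\ell^4e^{-\ga\ell}.
\]
Fix $A$ so that this is less than $T/(4t_0)$. Then for large $T$, the degree $D_n$ is at most $CA^{2/5}$ for at least half of the multiples $n\leq T$ of $t_0$. By (\ref{size}), $\rho_n$ decays exponentially. By (\ref{deriv}) and (\ref{loss}), $|(f^n)'(v)|$ grows exponentially.

So $f$ satisfies (1) and (2), although it belongs to $E$. This contradiction proves Theorem \ref{slice}. \qed

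\end{document}
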